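# Reed–Muller codes asymptotically meet the sphere-covering bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\rho(r,n)$ be the covering radius of the binary Reed–Muller code $\mathrm{RM}(r,n)$, and let $R_r$ be its rate. We prove that $\rho(r,n)/2^n=h^{-1}(1-R_r)+o(1)$ uniformly in $r$, where $h$ is the binary entropy function. Thus Reed–Muller codes of constant rate are asymptotically optimal covering codes. We also prove
$$\rho(r,n)\le 2^{n-1}-\tfrac12\sqrt{2^n\tbinom{n}{\le r-1}}\qquad(1\le r\le n).$$
For fixed $r\ge2$, this improves the second term of the Carlet–Mesnager bound by a factor of order $n^{(r-1)/2}$. When $r/n\to\alpha$, we determine $2^{n-1}-\rho(r,n)$ for $0<\alpha<1/2$, and $\rho(r,n)$ for $1/2<\alpha<1$, up to constant factors.

## 1. Introduction

The code $\mathrm{RM}(r,n)$ consists of the Boolean functions on $\mathbb F_2^n$ of degree at most $r$. Its covering radius $\rho(r,n)$ is the largest Hamming distance from a Boolean function to the code, that is, the maximum $r$th-order nonlinearity. Write
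$$N=2^n,\qquad \binom n{\le r}=\sum_{i\le r}\binom ni,\qquad R_r=\frac1N\binom n{\le r}.$$
Let $h$ be the binary entropy function in bits, with inverse $h^{-1}:[0,1]\to[0,1/2]$.

### Previous results

Small cases have been settled one at a time. Examples are $\rho(2,7)=40$ [14], $\rho(3,7)=20$ by Gao, Kan, Li and Wang [6], and recently $\rho(1,9)=242$ [8, 10, 15]. For $r=1$, the classical bound $\rho(1,n)\le 2^{n-1}-2^{n/2-1}$ [7] is attained for even $n$. Schmidt [13] proved that its second term is asymptotically sharp for odd $n$ as well.

The standard general lower bound is the sphere-covering bound, which holds for every code of the same length and size:
$$\rho(r,n)\ge N\,h^{-1}(1-R_r).\tag{1}$$
In particular,
$$2^{n-1}-\rho(r,n)\le\sqrt{\tfrac{\ln2}{2}\,2^n\tbinom n{\le r}}.\tag{2}$$

The best previous upper bounds known to us are listed below. They rest on the recursion $\rho(r,n)\le\rho(r,n-1)+\rho(r-1,n-1)$, analysed by Cohen and Litsyn [3]; see also [2, Chapter 9] and [5].

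* **Fixed $r\ge2$.** Carlet and Mesnager [1] proved
$$\rho(r,n)\le2^{n-1}-\tfrac{\sqrt{15}}2(1+\sqrt2)^{r-2}\,2^{n/2}+O(n^{r-2}).$$
This leaves open whether $(2^{n-1}-\rho(r,n))/2^{n/2}$ is unbounded.
* **$r/n\to\alpha\in(0,1/2)$.** One has $2^{n-1}-\rho(r,n)\ge2^{(\gamma-o(1))n}$, where $\gamma=\frac12+\alpha\log_2(1+\sqrt2)$ for $\alpha\le1-1/\sqrt2$ and $\gamma=h(\alpha)$ otherwise. This is exponentially smaller than the right side of (2).
* **$R_r\to R_*\in(0,1)$.** The recursion gives $\rho(r,n)/N\le(1-R_*)/2+o(1)$. At rate $1/2$ this is $0.25$, whereas (1) gives $0.1100\ldots$.
* **$r/n\to\alpha\in(1/2,1)$.** One has $\rho(r,n)=O\big(\binom nr\big)$, which exceeds (1) by a factor of order $n$.

### New results

**Theorem 1.** *As $n\to\infty$,*
$$\max_{0\le r\le n}\left|\frac{\rho(r,n)}{2^n}-h^{-1}(1-R_r)\right|\longrightarrow0 .$$

For example, every Boolean function differs from some polynomial of degree at most $n/2$ on at most a $0.1100\ldots+o(1)$ fraction of its inputs. No family of functions of the same size does asymptotically better.

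Theorem 1 is a covering counterpart of the theorems that Reed–Muller codes achieve channel capacity [9, 11]. Those theorems concern random noise, whereas Theorem 1 applies to every word.

**Theorem 2.** *For all $1\le r\le n$,*
$$\rho(r,n)\le2^{n-1}-\frac12\sqrt{2^n\binom n{\le r-1}}.$$

For $r=1$ this is the classical bound. For $r=2$ it replaces $\sqrt{15}$ by $\sqrt{n+1}$.

**Theorem 3.** *Let $1\le r\le n$ and $\varepsilon=1-R_{r-1}$. As $\varepsilon\to0$, uniformly in $r$ and $n$,*
$$\rho(r,n)\le(1+o(1))\,\frac{\varepsilon\,2^n}{\log_2(1/\varepsilon)}.$$

**Corollary 4.** *Suppose $r/n\to\alpha$. Then*
$$2^{n-1}-\rho(r,n)=\Theta_\alpha\Big(\sqrt{2^n\tbinom nr}\Big)\quad\text{if }0<\alpha<\tfrac12,$$
$$\rho(r,n)=\Theta_\alpha\Big(\tfrac1n\tbinom nr\Big)\quad\text{if }\tfrac12<\alpha<1.$$

*Proof.* In the first case, $\binom n{\le r-1}$ and $\binom n{\le r}$ are both $\Theta_\alpha\big(\binom nr\big)$. Apply Theorem 2 and (2).

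In the second case, $1-R_{r-1}$ and $1-R_r$ are both $\Theta_\alpha\big(2^{-n}\binom nr\big)=2^{-\Theta_\alpha(n)}$. Apply Theorem 3 and (1), using $h^{-1}(\varepsilon)\sim\varepsilon/\log_2(1/\varepsilon)$. ∎

### Method

We split a coset of $\mathrm{RM}(r,n)$ into cosets of $\mathrm{RM}(r-1,n)$ and put a Gibbs measure on each piece. We weight each piece by the *square* of its partition function. With these weights, the average covariance of any two distinct coordinates is exactly zero. This gives a differential inequality, from which Theorems 2 and 3 follow.

Theorem 1 needs an additional interpolation, which compares the worst-case covering problem with the erasure channel. The only substantial result we use without proof is that Reed–Muller codes achieve capacity on that channel [9].

Several ideas come from earlier work. The small rate difference between neighbouring Reed–Muller codes is also central to Reeves and Pfister [11]. Lemma 8 is a form of an inequality of Samorodnitsky [12]. Arguments with two copies of a spin system are classical in statistical mechanics, and the guiding picture is Derrida's random energy model [4].

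## 2. A decorrelation identity

Put $V=\mathbb F_2^n$. Identify a Boolean function $p$ with the vector $((-1)^{p(x)})_{x\in V}$, so that linear codes are subgroups of $\{\pm1\}^V$.

Fix $1\le r\le n$ and a coset $\mathcal A$ of $\mathrm{RM}(r,n)$ of minimum weight $\rho(r,n)$. Set
$$S(\sigma)=\sum_x\sigma_x,\qquad M=\frac1N\max_{\sigma\in\mathcal A}S(\sigma).$$
Then $\rho(r,n)=\frac N2(1-M)$, so we seek lower bounds on $M$.

Let $B=\mathrm{RM}(r-1,n)$ and $R=R_{r-1}$. The set $\mathcal A$ is the union of $J=2^{\binom nr}$ cosets of $B$. The letter $Q$ ranges over these cosets.

A *weight system* is a family $w$ of functions $w_x:\{\pm1\}\to[0,\infty)$, indexed by $x\in V$. Write $w(\sigma)=\prod_xw_x(\sigma_x)$, and define
$$Z_Q(w)=\frac1{|B|}\sum_{\sigma\in Q}w(\sigma),\qquad
\Phi(w)=\frac1{2N}\ln\Big(\frac1J\sum_QZ_Q(w)^2\Big).$$
If all $Z_Q$ vanish, then $\Phi=-\infty$. Otherwise put
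$$\pi_Q=\frac{Z_Q^2}{\sum_{Q'}Z_{Q'}^2}.$$
For $Z_Q>0$, let $\nu_Q$ be the probability measure on $Q$ proportional to $w(\sigma)$. We write $\langle\cdot\rangle_Q$, $\mathrm{Var}_Q$ and $\mathrm{Cov}_Q$ for its mean, variance and covariance. Averages over $Q$ with weights $\pi_Q$ are denoted by $\mathbb E_\pi$.

**Lemma 5.** *For every weight system with $\Phi>-\infty$ and all $x\ne x'$,*
$$\mathbb E_\pi\,\mathrm{Cov}_Q(\sigma_x,\sigma_{x'})=0.$$

*Proof.* Up to a positive factor, the left side equals
$$\sum_{\substack{\sigma,\tau\in\mathcal A\\ \sigma\tau\in B}}w(\sigma)w(\tau)(\sigma_x-\tau_x)(\sigma_{x'}-\tau_{x'}).\tag{3}$$
Choose an affine function $\chi:V\to\mathbb F_2$ with $\chi(x)=1$ and $\chi(x')=0$. Given a pair $(\sigma,\tau)$ in the sum, exchange the values of $\sigma$ and $\tau$ on the hyperplane $\{\chi=1\}$.

Write $\sigma\tau=(-1)^g$ with $\deg g\le r-1$. The exchange multiplies both words by $(-1)^{g\chi}$, and $\deg(g\chi)\le r$. So both words remain in $\mathcal A$, and their product is unchanged. The exchange is therefore an involution on the index set of (3).

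It preserves $w(\sigma)w(\tau)$ and $\sigma_{x'}-\tau_{x'}$, and it negates $\sigma_x-\tau_x$. Hence the sum is zero. ∎

**Lemma 6.** *Let $w^t$ be a smooth family of weight systems with $\Phi(w^t)>-\infty$, such that the support of each $w_x^t$ is independent of $t$. On these supports put $\psi_x=\ln w_x^t(\sigma_x)$, and let dots denote derivatives in $t$. Then*
$$N\frac d{dt}\Phi(w^t)=\sum_x\mathbb E_\pi\langle\dot\psi_x\rangle_Q,$$
$$N\frac{d^2}{dt^2}\Phi(w^t)\ge\sum_x\mathbb E_\pi\Big[\langle\ddot\psi_x\rangle_Q+\mathrm{Var}_Q(\dot\psi_x)\Big].$$

*Proof.* Direct differentiation gives
$$N\Phi'=\mathbb E_\pi(\ln Z_Q)',\qquad N\Phi''=\mathbb E_\pi(\ln Z_Q)''+2\,\mathrm{Var}_\pi\big((\ln Z_Q)'\big),$$
and
$$(\ln Z_Q)'=\sum_x\langle\dot\psi_x\rangle_Q,\qquad(\ln Z_Q)''=\sum_x\langle\ddot\psi_x\rangle_Q+\mathrm{Var}_Q\Big(\sum_x\dot\psi_x\Big).$$
Each $\dot\psi_x$ is an affine function of $\sigma_x$. By Lemma 5, the cross terms of the last variance vanish under $\mathbb E_\pi$. Dropping the nonnegative term $2\,\mathrm{Var}_\pi$ gives the inequality. ∎

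### The differential inequality

For $\beta\ge0$, take $w_x(s)=e^{\beta s}$ for all $x$. With respect to this weight system define
$$F(\beta)=\Phi(w),\qquad K(\beta)=\beta F'(\beta)-F(\beta),$$
$$m_{Q,x}=\langle\sigma_x\rangle_Q,\qquad q(\beta)=\frac1N\sum_x\mathbb E_\pi\, m_{Q,x}^2.$$
Every $Q$ is closed under negation, so $F(0)=F'(0)=0$. Lemma 6 gives $F''\ge1-q$. Hence
$$K(0)=0,\qquad K'(\beta)\ge\beta\,(1-q(\beta))\ge0.\tag{4}$$
Since $F(\beta)\le\beta M$ and $(F/\beta)'=K/\beta^2$,
$$M\ge\int_0^\infty\frac{K(\beta)}{\beta^2}\,d\beta.\tag{5}$$
All three theorems will follow from lower bounds on $K$.

Let $D_Q=\beta\langle S\rangle_Q-\ln Z_Q$. This is the relative entropy of $\nu_Q$ with respect to the uniform measure on $Q$. We have $2\ln Z_Q=2NF+\ln(J\pi_Q)$ and $\mathbb E_\pi\ln(J\pi_Q)\ge0$. Together with $\mathbb E_\pi\langle S\rangle_Q=NF'$, this gives
$$NK(\beta)\ge\mathbb E_\pi D_Q.\tag{6}$$

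We compare $K$ with the corresponding quantity for independent bits. Define
$$I(m)=\frac{1+m}2\ln(1+m)+\frac{1-m}2\ln(1-m)=\sum_{k\ge1}\frac{m^{2k}}{2k(2k-1)},$$
$$K_0(\beta)=I(\tanh\beta)=\beta\tanh\beta-\ln\cosh\beta.$$
Then $I(m)=\big(1-h(\frac{1-m}2)\big)\ln2$, and $q\mapsto I(\sqrt q)$ is convex and strictly increasing. Also $K_0(\beta)\le\min(\beta^2/2,\ln2)$, and
$$K_0'(\beta)=\beta(1-\tanh^2\beta),\qquad\int_0^b\frac{K_0(\beta)}{\beta^2}\,d\beta=\frac{\ln\cosh b}{b}.\tag{7}$$
The integral tends to $1$ as $b\to\infty$.

We shall twice use an elementary *comparison principle*: if $g$ is $C^1$ on $[0,b]$, $g(0)\le0$, and $g'\le0$ wherever $g>0$, then $g\le0$ on $[0,b]$.

## 3. Proof of Theorem 2

Let $T$ be an information set of $B$. Thus $|T|=RN$, and restriction to $T$ is a bijection from $Q$ to $\{\pm1\}^T$. Subadditivity of entropy gives
$$D_Q\ge\sum_{x\in T}I(m_{Q,x}).$$
Every translate of $T$ is also an information set. Averaging over the translates, as in Shearer's inequality, gives $D_Q\ge R\sum_xI(m_{Q,x})$. By (6) and Jensen's inequality,
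$$K(\beta)\ge R\,I\big(\sqrt{q(\beta)}\big).\tag{8}$$

Put $K_1(\beta)=R\,K_0(\beta/\sqrt R)$. Wherever $K<K_1$, inequality (8) forces $q<\tanh^2(\beta/\sqrt R)$. At such a point, (4) and (7) give
$$K'(\beta)\ge\beta\big(1-\tanh^2(\beta/\sqrt R)\big)=K_1'(\beta).$$
The comparison principle, applied to $K_1-K$, yields
$$K(\beta)\ge R\,K_0(\beta/\sqrt R)\qquad(\beta\ge0).\tag{9}$$
By (5) and (7), $M\ge\sqrt R$. Therefore $\rho(r,n)\le\frac N2(1-\sqrt R)$, which is Theorem 2. ∎

## 4. Proof of Theorem 1

Let $T_\lambda$ be a random set containing each coordinate independently with probability $\lambda$. For a linear code $C$, write
$$d_\lambda(C)=\mathbb E\dim(C|_{T_\lambda}).$$
Put
$$\kappa=\frac{\ln J}{N}=2^{-n}\binom nr\ln2=O(n^{-1/2}).$$
The main estimate is the following.

**Proposition 7.** *Let $\beta>0$, $0<\eta\le1$ and $\lambda=K_0(\beta)/\ln2\in(0,1)$. Then*
$$K(\beta)\ge\frac{\ln2}N\,d_\lambda(B)-\beta\Big(\eta+\frac{3200\sqrt\kappa}{\eta^2}\Big).$$

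### 4.1 An upper bound on partition functions

The next lemma is essentially the $\ell_\infty$ inequality of Samorodnitsky [12], applied to a linear code. We include its short proof.

**Lemma 8.** *Let $C$ be a binary linear code and let $0<\lambda<1$. Suppose that, for every coordinate $x$,*
$$0\le w_x\le1,\qquad\tfrac12\big(w_x(1)+w_x(-1)\big)\le2^{-\lambda}.$$
*Then the average $Z$ of $w(\sigma)$ over any coset of $C$ is at most $2^{-d_\lambda(C)}$.*

*Proof.* We use induction on the length, the case of length zero being trivial. Fix a coordinate $x$. Let $C_0$ and $C_1$ be the codes obtained by puncturing and by shortening $C$ at $x$.

If coordinate $x$ is constant on $C$, then $d_\lambda(C)=d_\lambda(C_0)$, and the claim follows from $w_x\le1$ and induction. Otherwise,
$$d_\lambda(C)=(1-\lambda)\,d_\lambda(C_0)+\lambda\big(1+d_\lambda(C_1)\big).$$
Let $Z_\pm$ be the average of $\prod_{x'\ne x}w_{x'}(\sigma_{x'})$ over the words of the coset with $\sigma_x=\pm1$. By symmetry, assume $Z_+\ge Z_-$. Write $Z_\pm=a(1\pm u)$ with $a\ge0$ and $0\le u\le1$. By induction, $a\le2^{-d_\lambda(C_0)}$ and $Z_+\le2^{-d_\lambda(C_1)}$. Now
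$$Z=a\Big[(1-u)\frac{w_x(1)+w_x(-1)}2+u\,w_x(1)\Big]\le a\big[(1-u)2^{-\lambda}+u\big]\le a\Big(\frac{1+u}2\Big)^\lambda,$$
where the last step uses the concavity of $z\mapsto z^\lambda$. The right side equals $a^{1-\lambda}(Z_+/2)^\lambda$, which is at most $2^{-d_\lambda(C)}$. ∎

### 4.2 Proof of Proposition 7

For $0\le t\le\beta$, let $\mathcal U_t$ consist of the following nonnegative functions of $s\in\{\pm1\}$:

* the *soft factors* $u_{t,y}(s)=e^{1-y}(y-ts)$, for $y\ge t$;
* the *hard factor* $v_t(s)=e^{(1+\eta)t}\,\mathbf 1[s=-1]$.

The soft factors are tangent lines to $s\mapsto e^{-ts}$. In particular, the inequality $z\le e^{z-1}$ gives
$$e^{1-y}(y-ts)\le e^{-ts}\qquad\text{for all real }s.\tag{10}$$
Define
$$\Psi(t)=\sup\big\{\Phi(w):\ w_x(s)=e^{\beta s}u_x(s),\ u_x\in\mathcal U_t\text{ for all }x\big\}.$$

We will show that $\Psi$ starts at $F(\beta)$ with slope at least $-F'(\beta)$, and that it is almost convex. So $\Psi(\beta)$ is at least $-K(\beta)$, up to a small error. Lemma 8 will bound $\Psi(\beta)$ from above.

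**Step 1: choice of a maximizer.** Put $c=\eta/20$. We claim that $\Psi$ is finite and continuous, and that the supremum is attained by a system in which every soft factor satisfies
$$|y-1|\le t,\qquad y-t\ge c.\tag{11}$$

With the other factors fixed, $\sum_QZ_Q^2$ is a convex nondecreasing function of the nonnegative pair $(u_x(1),u_x(-1))$. Also,
$$\partial_yu_{t,y}(s)=e^{1-y}(1+ts-y).$$
So both values of $u_{t,y}$ increase in $y$ for $y\le1-t$, and both decrease for $y\ge1+t$.

We may therefore restrict to $0\le y-t\le1$. Then $e^{2N\Psi(t)}$ is the maximum of a jointly continuous function over a fixed compact set. It is positive, because $u_{t,1+t}>0$. Thus $\Psi$ is finite and continuous, and there is a maximizer whose soft factors all satisfy $|y-1|\le t$.

Suppose one of these factors has $y-t<c$. Then $1-2t<c$, so $t>1/4$. Put $p=(y-t)e^{1-(y-t)}$, so that $0\le p\le ec\le\eta/7$. We have
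$$u_{t,y}\le p\,u_{t,1+t}+(1-p)\,v_t.$$
Indeed, equality holds at $s=1$. At $s=-1$, inequality (10) gives
$$(1-p)\,v_t(-1)\ge(1-\eta/7)(1+\eta/4)\,e^t\ge e^t\ge u_{t,y}(-1).$$
By monotonicity and convexity, one of $u_{t,1+t}$ and $v_t$ can replace $u_{t,y}$ without decreasing $\Phi$. Making such a replacement at each offending coordinate gives (11).

**Step 2: the endpoints.** Every member of $\mathcal U_0$ is at most $1$, and $u_{0,1}=1$. Hence $\Psi(0)=F(\beta)$.

For small $t$, take every factor to be $u_{t,1}(s)=1-ts$. The first formula of Lemma 6 shows that, for fixed $n$,
$$\Psi(t)\ge F(\beta)-tF'(\beta)-O(t^2)\qquad(t\downarrow0).\tag{12}$$

Now let $t=\beta$. By (10), a soft weight $e^{\beta s}u_{\beta,y}(s)$ is at most $1$. Its average over $s=\pm1$ is
$$\cosh\beta\cdot e^{1-y}(y-\beta\tanh\beta)\le\cosh\beta\cdot e^{-\beta\tanh\beta}=e^{-K_0(\beta)}=2^{-\lambda},$$
again by (10). The hard weight is $e^{\eta\beta}\mathbf 1[s=-1]$, and the indicator has average $1/2\le2^{-\lambda}$.

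So every admissible weight, divided by $e^{\eta\beta}$, satisfies the hypotheses of Lemma 8. Applying that lemma to each $Q$ gives
$$\Psi(\beta)\le\eta\beta-\frac{\ln2}N\,d_\lambda(B).\tag{13}$$

**Step 3: a maximizer is almost stationary for a typical $Q$.** Fix $0<t<\beta$ and a maximizer $w$ satisfying (11). In this step and the next, $\pi$ and $\langle\cdot\rangle_Q$ refer to $w$.

Let $X$ be the set of coordinates with soft factors. For $x\in X$, write $y_x=1+ta_x$ with $|a_x|\le1$, and put
$$\ell_x=y_x-t\sigma_x=1+t(a_x-\sigma_x),\qquad\xi_x=\frac{a_x-\sigma_x}{\ell_x}.$$
Then $\ell_x\ge c$, $|\xi_x|\le2/c$ and $1/\ell_x=1-t\xi_x$. We claim that
$$\frac1N\sum_{x\in X}\mathbb E_\pi\big[\langle\xi_x\rangle_Q^2\big]\le\omega(t):=\frac4{c^2}\min\Big(1,\frac\kappa{t^2}\Big).\tag{14}$$

The bound $4/c^2$ is immediate. For the other bound, fix $Q$ with $\pi_Q>0$, and set
$$\gamma_x=\langle1/\ell_x\rangle_Q-1=-t\langle\xi_x\rangle_Q,\qquad\delta_x=\frac{c^2\gamma_x}2.$$
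Since $0<1/\ell_x\le1/c$, we have $|\gamma_x|\le1/c$ and $|\delta_x|\le c/2$. So replacing $y_x$ by $y_x+\delta_x$ for all $x\in X$ gives another admissible system $w'$. It satisfies
$$w'(\sigma)=w(\sigma)\prod_{x\in X}e^{-\delta_x}\Big(1+\frac{\delta_x}{\ell_x}\Big).$$
Apply Jensen's inequality, followed by $\ln(1+z)\ge z-z^2$ for $|z|\le1/2$:
$$\ln\frac{Z_Q(w')}{Z_Q(w)}\ge\sum_{x\in X}\Big(\delta_x\gamma_x-\frac{\delta_x^2}{c^2}\Big)=\frac{c^2}4\sum_{x\in X}\gamma_x^2.$$
On the other hand, maximality of $w$ gives
$$Z_Q(w')^2\le\sum_{Q'}Z_{Q'}(w')^2\le\sum_{Q'}Z_{Q'}(w)^2=\frac{Z_Q(w)^2}{\pi_Q}.$$
Combining the two inequalities,
$$\frac{c^2t^2}2\sum_{x\in X}\langle\xi_x\rangle_Q^2\le\ln\frac1{\pi_Q}.$$
Average over $Q$ and use $\mathbb E_\pi\ln(1/\pi_Q)\le\ln J=\kappa N$. This proves (14).

**Step 4: almost convexity.** Keep $X$ and the $a_x$ fixed. For $t'$ near $t$, use the factor $u_{t',1+t'a_x}$ at each $x\in X$ and the factor $v_{t'}$ elsewhere. By (11), these factors belong to $\mathcal U_{t'}$, and their supports do not change. Let $\phi(t')$ be the resulting value of $\Phi$. Then $\phi$ is smooth, $\phi\le\Psi$ near $t$, and $\phi(t)=\Psi(t)$.

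Apply Lemma 6 at $t'=t$. Hard coordinates contribute zero. For $x\in X$ we have $\dot\psi_x=-a_x+\xi_x$ and $\ddot\psi_x=-\xi_x^2$, so
$$\langle\ddot\psi_x\rangle_Q+\mathrm{Var}_Q(\dot\psi_x)=-\langle\xi_x\rangle_Q^2.$$
By (14), $\phi''(t)\ge-\omega(t)$.

Put $\Gamma(t)=\int_0^t(t-z)\,\omega(z)\,dz$. Then $\Gamma(0)=\Gamma'(0)=0$ and $\Gamma''=\omega$. At every point of $(0,\beta)$, the continuous function $\Psi+\Gamma$ is touched from below by a $C^2$ function whose second derivative at that point is nonnegative.

It follows that $\Psi+\Gamma$ is convex on $[0,\beta]$. Otherwise, after subtracting a chord and adding a sufficiently small positive multiple of $t^2$, it would have an interior local maximum. The touching function at that point, modified in the same way, would have both a local maximum and a positive second derivative there, which is impossible.

Convexity and (12) now give
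$$\Psi(\beta)+\Gamma(\beta)\ge F(\beta)-\beta F'(\beta)=-K(\beta).$$
Finally,
$$\Gamma(\beta)\le\beta\int_0^\infty\omega(z)\,dz=\frac{8\beta\sqrt\kappa}{c^2}=\frac{3200\,\beta\sqrt\kappa}{\eta^2}.$$
Together with (13), this proves Proposition 7. ∎

### 4.3 Completion of the proof

We use the following theorem of Kudekar, Kumar, Mondelli, Pfister, Şaşoğlu and Urbanke.

**Erasure theorem [9].** *Consider a sequence of Reed–Muller codes with increasing lengths and rates tending to $R_*\in(0,1)$. Fix $\lambda\in(R_*,1)$. Then the expected fraction of coordinates of a codeword that are not determined by its restriction to $T_\lambda$ tends to zero.*

By (1) and compactness, it suffices to prove
$$\limsup\frac{\rho(r,n)}N\le h^{-1}(1-R_*)$$
along every sequence with $n\to\infty$ and $R_r\to R_*\in[0,1]$.

If $R_*=0$, this follows from $\rho(r,n)\le N/2$. Otherwise $r\ge1$ eventually, and $R=R_{r-1}\to R_*$. If $R_*=1$, Theorem 2 applies. So assume $0<R_*<1$.

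For any set $T$, the difference $\dim B-\dim(B|_T)$ is at most the number of coordinates not determined by the restriction to $T$. The erasure theorem therefore gives $d_{\lambda'}(B)/N\to R_*$ for each $\lambda'\in(R_*,1)$.

For $\lambda\le\lambda'$ we have $d_\lambda(B)\ge(\lambda/\lambda')\,d_{\lambda'}(B)$. To see this, obtain $T_\lambda$ by keeping each element of $T_{\lambda'}$ with probability $\lambda/\lambda'$, and count the surviving elements of an information set of $B|_{T_{\lambda'}}$. Consequently,
$$\liminf\frac{d_\lambda(B)}N\ge\min(\lambda,R_*)\qquad(0<\lambda<1).$$

In Proposition 7, let $n\to\infty$ and then $\eta\to0$. For every $\beta>0$ we obtain
$$\liminf K(\beta)\ge\min\big(K_0(\beta),\,R_*\ln2\big).$$
Define $\beta_*$ by $K_0(\beta_*)=R_*\ln2$. Since $K\ge0$, Fatou's lemma applies to (5). Using (7),
$$\liminf M\ge\int_0^{\beta_*}\frac{K_0(\beta)}{\beta^2}\,d\beta+\frac{K_0(\beta_*)}{\beta_*}
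=\frac{\ln\cosh\beta_*+K_0(\beta_*)}{\beta_*}=\tanh\beta_*.$$
The definition of $\beta_*$ says that $(1-\tanh\beta_*)/2=h^{-1}(1-R_*)$. Since $\rho(r,n)/N=(1-M)/2$, Theorem 1 follows. ∎

## 5. Proof of Theorem 3

Let $\varepsilon=1-R$ be sufficiently small. Put $L=\ln(1/\varepsilon)$ and $G=K_0-K$. By (5) and (7),
$$1-M\le\int_0^\infty\frac{G(\beta)}{\beta^2}\,d\beta.\tag{15}$$
Since $K_0$ is increasing, (9) gives $K\ge RK_0$. Hence
$$G(\beta)\le\varepsilon\min(\beta^2/2,\ \ln2).\tag{16}$$
We use the dual code to show that $G$ is much smaller than $\varepsilon$ until $\beta$ is about $L/2$.

Put $\theta=1-2\varepsilon L\in(0,1)$, so that $\theta^{1/\varepsilon}\le\varepsilon^2$. Identify words of $B^\perp$ with their supports $A\subseteq V$. Let $T$ be an information set of $B^\perp$. Then $|T|=\varepsilon N$, and all translates of $T$ are information sets.

The average of $|A\cap(T+v)|$ over $v\in V$ is $\varepsilon|A|$. By convexity of $z\mapsto\theta^z$,
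$$\sum_{A\in B^\perp}\theta^{|A|}\le\frac1N\sum_{v\in V}\sum_{A\in B^\perp}\theta^{|A\cap(T+v)|/\varepsilon}=(1+\theta^{1/\varepsilon})^{\varepsilon N}\le e^{\varepsilon^3N}.$$
The uniform average of $\prod_{x\in A}\sigma_x$ over $Q$ is $\pm1$ if $A\in B^\perp$, and zero otherwise. Expanding the product therefore gives
$$\frac1{|Q|}\sum_{\sigma\in Q}\prod_x(1+\theta m_{Q,x}\sigma_x)\le e^{\varepsilon^3N}.$$
By the Gibbs variational inequality,
$$D_Q\ge\sum_x\big\langle\ln(1+\theta m_{Q,x}\sigma_x)\big\rangle_Q-\varepsilon^3N=\sum_xI_\theta(m_{Q,x})-\varepsilon^3N,$$
where
$$I_\theta(m)=\frac{1+m}2\ln(1+\theta m)+\frac{1-m}2\ln(1-\theta m)=\sum_{k\ge1}\Big(\frac{\theta^{2k-1}}{2k-1}-\frac{\theta^{2k}}{2k}\Big)m^{2k}.$$
The coefficients are positive, so $I_\theta(\sqrt q)$ is convex and increasing in $q$. By (6) and Jensen's inequality,
$$K\ge I_\theta(\sqrt q)-\varepsilon^3.\tag{17}$$

Let $z=\tanh\beta$. The difference $I(z)-I_\theta(z)$ is the relative entropy between two $\pm1$ variables with means $z$ and $\theta z$. Bounding it by their $\chi^2$-divergence gives
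$$I(z)-I_\theta(z)\le\frac{(1-\theta)^2z^2}{1-\theta^2z^2}\le(1-\theta)^2\sinh^2\beta\le\varepsilon^2L^2e^{2\beta}.\tag{18}$$

Set $b=\frac12(L-6\ln L)>0$, and let $0\le\beta\le b$. There are two cases.

* If $q(\beta)\ge\tanh^2\beta$, then (17) and (18) give $G(\beta)\le\varepsilon/L^4+\varepsilon^3\le2\varepsilon/L^4$.
* If $q(\beta)<\tanh^2\beta$, then (4) and (7) give $G'(\beta)\le0$.

By the comparison principle, $G\le2\varepsilon/L^4$ throughout $[0,b]$. Inserting this and (16) into (15),
$$1-M\le\int_0^\infty\min\Big(\frac\varepsilon2,\frac{2\varepsilon}{L^4\beta^2}\Big)d\beta+\int_b^\infty\frac{\varepsilon\ln2}{\beta^2}\,d\beta=\frac{2\varepsilon}{L^2}+\frac{\varepsilon\ln2}b.$$
Therefore
$$\rho(r,n)\le\varepsilon N\Big(\frac{\ln2}{L-6\ln L}+\frac1{L^2}\Big)=(1+o(1))\frac{\varepsilon N}{\log_2(1/\varepsilon)}.\qquad∎$$

## 6. What remains open

The method loses one degree: it bounds $\rho(r,n)$ in terms of the dimension of $\mathrm{RM}(r-1,n)$. This loss is negligible at constant rate, and it costs a constant factor in Corollary 4.

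For fixed $r\ge2$ it leaves a gap of order $\sqrt n$:
$$c_r\,n^{(r-1)/2}\le\frac{2^{n-1}-\rho(r,n)}{2^{n/2}}\le C_r\,n^{r/2}.$$
For $r=1$ the lower estimate has the correct order. We do not know the correct order for any fixed $r\ge2$. When $n-r$ is fixed, Theorem 3 does not improve the bound of Cohen and Litsyn. Our proofs also give no efficient algorithm for finding the nearby codeword.
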